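\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\grad}{grad}

\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\tw}{\tilde\omega}
\newcommand{\ee}{\mathrm e}
\newcommand{\dc}{d^{\mathrm c}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Calabi-Yau equation without symmetry assumptions]
{The Calabi-Yau equation on the Kodaira-Thurston manifold, without symmetry assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Calabi-Yau equation on the Kodaira-Thurston manifold for an arbitrary smooth normalized volume form. The same holds on every $4$-dimensional almost-K\"ahler nilmanifold whose almost-complex structure is invariant. Along the way we reduce Donaldson's conjecture, on any compact $4$-manifold, to an $L^2$ bound for the solution.
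\end{abstract}

\maketitle

\section{Introduction and statement of the results}

By Yau's theorem \cite{Y}, each K\"ahler class on a compact complex manifold contains exactly one K\"ahler form with a prescribed volume form of the correct total mass. The same problem can be posed on a compact almost-K\"ahler $4$-manifold $(M,\Omega,J)$. Given $F\in C^\infty(M)$ with
\begin{equation}\label{eqn:norm}
\int_M \ee^F\,\Omega^2=\int_M\Omega^2,
\end{equation}
one looks for a symplectic form $\tw$, compatible with $J$, which solves the \emph{Calabi-Yau equation}
\begin{equation}\label{eqn:CY}
\tw^2=\ee^F\,\Omega^2,\qquad [\tw]=[\Omega].
\end{equation}

Donaldson \cite{D} proved that there is at most one solution. He conjectured that solutions satisfy $C^\infty$ a priori bounds, even when $\Omega$ only tames $J$. The bounds were obtained by Weinkove \cite{W} for almost-K\"ahler structures with small Nijenhuis tensor, and by Tosatti, Weinkove and Yau \cite{TWY} under a curvature hypothesis. In general they follow from a suitable control of a scalar potential \cite{W,TWY,TW3}, or of a primitive of $\tw-\Omega$ \cite{To}. One motivation for the conjecture was Donaldson's tamed-to-compatible question, to which the recent preprint \cite{O} gives a positive answer. That statement does not prescribe the volume form, and we do not use it.

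The standard non-K\"ahler test case for \eqref{eqn:CY} is the \emph{Kodaira-Thurston manifold} $M=(\Gamma\backslash\Nil^3)\times S^1$, where
\begin{equation*}
\Nil^3=\left\{\left[\begin{smallmatrix}1&x&z\\0&1&y\\0&0&1\end{smallmatrix}\right]\;:\; x,y,z \in \mathbb R\right\}
\end{equation*}
and $\Gamma$ is the subgroup defined by $x,y,z\in\mathbb Z$. If $t$ is the coordinate on $S^1$, the forms
\begin{equation*}
e^1=dy,\quad e^2=dx,\quad e^3=dt,\quad e^4=dz-x\,dy
\end{equation*}
trivialize $T^*M$. For each $\theta\in[0,2\pi)$, the metric $\sum_k e^k\otimes e^k$ and the symplectic form
\begin{equation*}
\omega_\theta=(\cos\theta\, e^1+\sin\theta\, e^2)\wedge e^3+e^4\wedge(-\sin\theta\, e^1+\cos\theta\, e^2)
\end{equation*}
determine an almost-K\"ahler structure $(\omega_\theta,J_\theta)$.

On this manifold Tosatti and Weinkove \cite{TW1} solved \eqref{eqn:CY} for $F$ independent of $z$ and $t$. Other cases with $T^2$-symmetry, also on other torus bundles, are treated in \cite{FLSV,BFV1,V}. Buzano, Fino and Vezzoni \cite{BFV2} required only that $F$ be independent of $z$, provided $\cos\theta=0$ or $\tan\theta\in\mathbb Q$. The restriction on $\theta$ was then removed in \cite{TW3}, which is, to our knowledge, the most general result available. In \cite{BFV2,TW3} the symmetry of $F$ serves to turn the system \eqref{eqn:CY} into a scalar equation on a $3$-torus.

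We show that no symmetry is needed.

\begin{theorem}\label{thm:KT}
Let $M$ be the Kodaira-Thurston manifold and let $(\Omega,J)=(\omega_\theta,J_\theta)$, with $\theta$ arbitrary. For every $F\in C^\infty(M)$ satisfying \eqref{eqn:norm}, there is exactly one smooth $J$-compatible symplectic form $\tw$ solving \eqref{eqn:CY}.
\end{theorem}

The proof works on every $4$-dimensional \emph{nilmanifold}, that is, on every compact quotient $\Gamma\backslash G$ of a simply connected $4$-dimensional nilpotent Lie group by a lattice. A tensor on $\Gamma\backslash G$ is called \emph{invariant} if its lift to $G$ is left-invariant. Theorem~\ref{thm:KT} is a special case of the following

\begin{theorem}\label{thm:nil}
Let $J$ be an invariant almost-complex structure on a $4$-dimensional nilmanifold $M$, and let $\Omega$ be any symplectic form compatible with $J$. For every $F\in C^\infty(M)$ satisfying \eqref{eqn:norm}, there is exactly one smooth $J$-compatible symplectic form $\tw$ solving \eqref{eqn:CY}. If $F$ ranges in a bounded subset of $C^\infty(M)$, then $\tw$ remains bounded in $C^\infty$.
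\end{theorem}

Thus the estimates conjectured by Donaldson hold for all these almost-complex structures. The first step of the proof is valid on an arbitrary manifold.

\begin{theorem}\label{thm:L2}
Let $(M,\Omega)$ be a compact connected symplectic $4$-manifold and let $J$ be tamed by $\Omega$. Set $\omega=\Omega^{1,1}$ and $g=\omega(\cdot,J\cdot)$. Then every $J$-compatible symplectic form $\tw$ with $\tw^2=\ee^F\omega^2$ satisfies
\begin{equation*}
\norm{\tw}_{C^0(g)}\le \exp\Bigl(C\norm{\tw}_{L^2(g)}^2\Bigr),
\end{equation*}
where $C$ depends only on $M$, $\Omega$, $J$ and on an upper bound for $\norm{F}_{C^2}$.
\end{theorem}

For comparison, the interior estimate of B\l ocki and Dinew \cite{BD} for the complex Monge-Amp\`ere equation in $\mathbb C^2$ starts from an $L^p$ bound on the Laplacian with $p>2$. Together with \cite{TWY}, Theorem~\ref{thm:L2} shows that Donaldson's conjecture is equivalent to an $L^2$ bound for $\tw$. We prove this bound only in the setting of Theorem~\ref{thm:nil}, and the general conjecture is not settled here.

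\medskip
Theorem~\ref{thm:L2} is proved in Section~\ref{sec:red}, and the $L^2$ bound in Section~\ref{sec:est}. The latter comes from comparing $N=2+\norm{\lambda}_{L^2}$, where $\lambda$ is the trace of $\tw$, with a weighted Dirichlet integral $\mathcal E$ of $\log\lambda$. On any almost-K\"ahler $4$-manifold, the condition $[\tw]=[\Omega]$ gives $N\le C(1+\mathcal E^{1/2}\log N)$. The general bound $\mathcal E\le CN^2$ is too weak to exploit this. On a nilmanifold we estimate the derivatives of $\tw$ one direction at a time, starting from the centre of the Lie algebra, and obtain $\mathcal E\le CN^{31/16}$. Section~\ref{sec:proof} concludes by the continuity method.

\section{Reduction to an $L^2$-estimate}\label{sec:red}

In this section $M,\Omega,J,\omega,g,\tw$ and $F$ are as in Theorem~\ref{thm:L2}. The letters $A$, $C$, $c$ denote positive constants depending only on $M$, $\Omega$, $J$ and an upper bound for $\norm{F}_{C^2}$. The values of $C$ and $c$ may change from line to line. Unless otherwise stated, norms, distances and balls refer to $g$, and functions are integrated against $dV=\omega^2/2$. For a $1$-form $\xi$ we set $J\xi=-\xi\circ J$, and for a function $h$ we set $\dc h=Jdh$.

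Let $\tilde g=\tw(\cdot,J\cdot)$. At each point $T^*M$ is the orthogonal sum of two $J$-invariant planes, with unit area forms $\tau_1$, $\tau_2$, such that
\begin{equation*}
\omega=\tau_1+\tau_2,\qquad \tw=\lambda_1\tau_1+\lambda_2\tau_2,\qquad \lambda_i>0,\qquad \lambda_1\lambda_2=\ee^F.
\end{equation*}
Set
\begin{equation*}
\lambda=\lambda_1+\lambda_2=\tfrac12\tr_g\tilde g,\qquad \ell=\log\lambda,\qquad N=2+\norm{\lambda}_{L^2}.
\end{equation*}
Then $\tw\wedge\omega=\lambda\,dV$, $\abs{\tw}\le\lambda\le\sqrt2\abs{\tw}$ and $\lambda\ge2\ee^{F/2}\ge c$. In particular $N\le C\norm{\tw}_{L^2}$.

Define a scalar product on $1$-forms and an operator on functions by
\begin{equation*}
\langle\xi,\zeta\rangle_*\,dV=\xi\wedge J\zeta\wedge\tw,\qquad (Lh)\,dV=d\dc h\wedge\tw.
\end{equation*}
They are $\ee^F$ times the scalar product and the Laplace-Beltrami operator of $\tilde g$. Since $\tw$ is closed,
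\begin{equation*}
\int_M h_1\,Lh_2\,dV=-\int_M\langle dh_1,dh_2\rangle_*\,dV=\int_M h_2\,Lh_1\,dV.
\end{equation*}
If $\xi_1$, $\xi_2$ are the components of $\xi$ in the two planes, then
\begin{equation*}
\abs{\xi}_*^2=\lambda_2\abs{\xi_1}^2+\lambda_1\abs{\xi_2}^2,\qquad
\abs{\xi\wedge\tw}^2=\lambda_2^2\abs{\xi_1}^2+\lambda_1^2\abs{\xi_2}^2.
\end{equation*}
Hence
\begin{equation}\label{eqn:alg}
\lambda\abs{\xi}_*^2=\abs{\xi\wedge\tw}^2+\ee^F\abs{\xi}^2.
\end{equation}
We also have
\begin{equation}\label{eqn:CS}
\abs{\xi}_*^2\le\lambda\abs{\xi}^2,\qquad \abs{\xi\wedge\zeta\wedge\tw}\le\abs{\xi}_*\abs{\zeta}_*.
\end{equation}

We rely on two results of Tosatti, Weinkove and Yau. The first follows from \cite[Lemma~3.2]{TWY}; see also \cite[Section~2]{To}. The second is stated in this form in \cite[Theorem~3.3]{TW2}.

\begin{theorem}[\cite{TWY}]\label{thm:TWY}
With the above notation:
\begin{enumerate}
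\item[(i)] $\Delta_{\tilde g}\log\tr_g\tilde g\ge -C\tr_{\tilde g}g-C$, where $\Delta_{\tilde g}=\ee^{-F}L$;
\item[(ii)] if $[\tw]=[\Omega]$, there are $C^\infty$ a priori bounds on $\tw$ depending only on $M$, $\Omega$, $J$, on $C^\infty$ bounds for $F$ and on an upper bound for $\norm{\tw}_{C^0}$.
\end{enumerate}
\end{theorem}

Since $\tr_{\tilde g}g=2\ee^{-F}\lambda$ and $\lambda\ge c$, part (i) gives $L\ell\ge-A\lambda$. Therefore
\begin{equation}\label{eqn:Lpower}
L(\lambda^m)\ge m^2\lambda^m\abs{d\ell}_*^2-Am\lambda^{m+1},\qquad\textup{for all $m\ge0$}.
\end{equation}
Integrating, and using \eqref{eqn:alg}, we get
\begin{equation}\label{eqn:cacc}
c\int_M\lambda^{m-1}\abs{d\ell}^2\,dV\le\int_M\lambda^m\abs{d\ell}_*^2\,dV\le\frac Am\int_M\lambda^{m+1}\,dV,\qquad\textup{for all $m>0$}.
\end{equation}

The next proposition is a version, for the positive current $\lambda^m\tw$, of the monotonicity of Lelong and Skoda \cite{S}. For $m=0$, compare \cite[Section~5]{TW2}. The test function is a regularization of Chirka's plurisubharmonic function $\log\abs z+B\abs z$ (see \cite{IR}).

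\begin{proposition}\label{pro:morrey}
For every $m\ge0$ there is a constant $C_m$, depending on $m$ and on the same data as $C$, such that
\begin{equation*}
\int_{B_r(q)}\lambda^{m+1}\,dV\le C_m\,r^2\int_M\lambda^{m+1}\,dV,\qquad\textup{for all $q\in M$ and $r>0$}.
\end{equation*}
\end{proposition}

\begin{proof}
Fix $0<r_0<1/4$ such that $3r_0$ is less than the injectivity radius. We may assume $r<r_0$. Let $z$ be normal coordinates on $B_{2r_0}(q)$, and let $J_0$ be the constant complex structure equal to $J$ at $z=0$. If $h$ is a function and $X$ has Euclidean length $1$, then
\begin{equation}\label{eqn:levi}
d\dc h(X,JX)=\partial^2h(X,X)+\partial^2h(J_0X,J_0X)+O\bigl(\abs z\,\lvert\partial^2h\rvert+\abs{\partial h}\bigr),
\end{equation}
where $\partial h$ and $\partial^2h$ are the Euclidean gradient and Hessian.

Set $\rho=(r^2+\abs z^2)^{1/2}<1$ and $b=(z\cdot X)^2+(z\cdot J_0X)^2\le\abs z^2$. For $h=\log\rho$ the two main terms of \eqref{eqn:levi} add up to $2\rho^{-2}-2b\rho^{-4}\ge2r^2\rho^{-4}$, and the error is $O(\rho^{-1})$. For $h=\rho$ they add up to $2\rho^{-1}-b\rho^{-3}\ge\rho^{-1}$, and the error is $O(1)$. Since $\abs{\log\rho}\le\rho^{-1}$, for every $B>0$ the negative function $h=\log\rho+B(\rho-1)$ satisfies
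\begin{equation*}
(d\dc h+Am\,h\,\omega)(X,JX)\ge\frac{2r^2}{\rho^4}+\frac{B-C(1+m)}{\rho}-CB(1+m).
\end{equation*}
Choose $B$ so that the middle term vanishes.

Let $\psi=\chi h\le0$, where $\chi$ is a cut-off function, independent of $r$, supported in $B_{2r_0}(q)$ and equal to $1$ on $B_{r_0}(q)$. Outside $B_{r_0}(q)$ the $C^2$ norm of $\psi$ is bounded independently of $r$ and $q$. On $B_r(q)$ we have $2r^2\rho^{-4}\ge r^{-2}/2$. Hence, on all of $M$,
\begin{equation*}
(d\dc\psi)^{1,1}+Am\,\psi\,\omega\ge\bigl(c\,r^{-2}\,\mathbf 1_{B_r(q)}-C_m\bigr)\,\omega.
\end{equation*}
Wedge this with the positive $(1,1)$-form $\lambda^m\tw$ and integrate:
\begin{align*}
\frac c{r^2}\int_{B_r(q)}\lambda^{m+1}\,dV-C_m\int_M\lambda^{m+1}\,dV
&\le\int_M\lambda^m(L\psi+Am\lambda\psi)\,dV\\
&=\int_M\psi\,\bigl(L(\lambda^m)+Am\lambda^{m+1}\bigr)\,dV.
\end{align*}
The last integral is non-positive by \eqref{eqn:Lpower}.
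\end{proof}

\begin{proposition}\label{pro:moser}
Let $\Lambda=2+\max_M\lambda$. Then $\Lambda\le C\norm{\lambda}_{L^8}^2$.
\end{proposition}

\begin{proof}
For $p\ge8$, estimate \eqref{eqn:cacc} with $m=p+1$ gives
\begin{equation*}
\int_M\lvert d(\lambda^{p/2})\rvert^2\,dV=\frac{p^2}4\int_M\lambda^p\abs{d\ell}^2\,dV\le Cp\,\Lambda^2\int_M\lambda^p\,dV.
\end{equation*}
By the Sobolev embedding $W^{1,2}\subset L^4$ we get $\norm{\lambda}_{L^{2p}}\le(Cp\Lambda^2)^{1/p}\norm{\lambda}_{L^p}$. Iterate along $p_k=8\cdot2^k$, $k\ge0$. Since $\sum_k1/p_k=1/4$ and $\sum_k(\log p_k)/p_k<\infty$, we obtain $\max\lambda\le C\Lambda^{1/2}\norm{\lambda}_{L^8}$. Finally $\Lambda\le C\max\lambda$, because $\lambda\ge c$.
\end{proof}

Let $\Delta=dd^*+d^*d$ be the Hodge Laplacian of $g$ and $\mathcal G$ its Green operator. For $k=1,2$ and a function $w\ge0$, set
\begin{equation*}
I_kw(q)=\int_M\dist(q,\cdot)^{k-4}\,w\,dV.
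\end{equation*}
The classical bounds for the Green kernel and for the composition of Riesz potentials read
\begin{equation}\label{eqn:green}
\abs{\mathcal G\gamma}\le CI_2\abs\gamma,\qquad\abs{\nabla\mathcal G\gamma}\le CI_1\abs\gamma,\qquad I_1I_1w\le CI_2w,
\end{equation}
for every differential form $\gamma$. Moreover, if $H\ge2$ and
\begin{equation}\label{eqn:growth}
\int_{B_r(q)}w\,dV\le C\min\{r^2,Hr^3\},\qquad\textup{for all $q\in M$ and $0<r\le\diam M$},
\end{equation}
then a decomposition into dyadic annuli gives
\begin{equation}\label{eqn:log}
I_2w\le C\sum_{k\ge0}\min\{1,2^{-k}H\}\le C\log H.
\end{equation}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:L2}}]
Consider the probability density $w=\lambda^8/\norm{\lambda}_{L^8}^8$. By Proposition~\ref{pro:morrey} with $m=7$, and since $w\le C\Lambda^8$, condition \eqref{eqn:growth} holds with $H=\Lambda^8$. Hence $v=\mathcal Gw$ satisfies $\abs v\le C\log\Lambda$. As $v$ has zero mean and $\Delta v=w-1/\Vol M$, we obtain
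\begin{equation*}
\norm{dv}_{L^2}^2=\int_Mvw\,dV\le C\log\Lambda.
\end{equation*}
By \eqref{eqn:cacc} with $m=1$ we have $\norm{d\ell}_{L^2}\le CN$. Since $\ell\le\lambda^2$, it follows that
\begin{equation*}
\int_M\ell w\,dV=\frac1{\Vol M}\int_M\ell\,dV+\int_M\langle d\ell,dv\rangle\,dV\le CN^2+CN(\log\Lambda)^{1/2}.
\end{equation*}
On the other hand, Jensen's inequality gives $\int_Mw\log w\,dV\ge-\log\Vol M$. Together with Proposition~\ref{pro:moser}, this yields
\begin{equation*}
\int_M\ell w\,dV\ge\log\norm{\lambda}_{L^8}-C\ge\tfrac12\log\Lambda-C.
\end{equation*}
The last two estimates imply $\log\Lambda\le CN^2\le C\norm{\tw}_{L^2}^2$.
\end{proof}

\section{A priori estimates}\label{sec:est}

From now on $\Omega$ is compatible with $J$, so that $\omega=\Omega$, and $\tw$ is a solution of \eqref{eqn:CY}. The cohomological condition gives
\begin{equation}\label{eqn:L1}
\int_M\lambda\,dV=\int_M\tw\wedge\Omega=2\Vol M.
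\end{equation}
Set
\begin{equation*}
\mathcal E=\int_M\lambda\abs{d\ell}_*^2\,dV.
\end{equation*}
By \eqref{eqn:cacc} with $m=1$ we have
\begin{equation}\label{eqn:Etriv}
\mathcal E\le AN^2.
\end{equation}

Recall that, for an almost-Hermitian metric in dimension $4$, the anti-self-dual $2$-forms are the primitive $(1,1)$-forms. The self-dual ones are spanned by the fundamental form and the $J$-anti-invariant forms.

\subsection{Estimate of a primitive}

In this subsection $M$ is still an arbitrary compact connected almost-K\"ahler $4$-manifold. Up to normalization, the function $u$ below is one of the almost-K\"ahler potentials introduced in \cite{W}.

\begin{proposition}\label{pro:prim}
We can write $\tw=\Omega+d\alpha$ with $\alpha=\dc u+a$, where the smooth function $u$ and the smooth $1$-form $a$ satisfy
\begin{equation*}
\norm u_{C^0}+\norm a_{C^0}\le C\log N.
\end{equation*}
\end{proposition}

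\begin{proof}
Let $\gamma=\tw-\Omega$. Since $\tw-\frac\lambda2\Omega$ is anti-self-dual, we have $\gamma+*\gamma=(\lambda-2)\Omega$. Since $\gamma$ is exact, we have $\gamma=dd^*\mathcal G\gamma$ and $d^*\mathcal G(*\gamma)=\mathcal Gd^*(*\gamma)=0$. Thus $\gamma=d\alpha$ with
\begin{equation*}
\alpha=d^*\mathcal G\bigl((\lambda-2)\Omega\bigr).
\end{equation*}
Let $u=\mathcal G(2-\lambda)$, so that $\Delta u=2-\lambda$ by \eqref{eqn:L1}. As $\Omega$ is harmonic, the Weitzenb\"ock formula gives
\begin{equation*}
\Delta(u\Omega)=(2-\lambda)\Omega-2\nabla_{\grad u}\Omega.
\end{equation*}
Moreover $-d^*(u\Omega)=*(du\wedge\Omega)=\dc u$. Hence
\begin{equation*}
\alpha=\dc u+a,\qquad\textup{with}\quad a=-2d^*\mathcal G(\nabla_{\grad u}\Omega).
\end{equation*}
From $\abs{2-\lambda}\le C\lambda$ and \eqref{eqn:green} we get
\begin{equation*}
\abs u\le CI_2\lambda,\qquad\abs a\le CI_1\abs{du}\le CI_1I_1\lambda\le CI_2\lambda.
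\end{equation*}
Proposition~\ref{pro:morrey} with $m=0$ and \eqref{eqn:L1} give $\int_{B_r(q)}\lambda\,dV\le Cr^2$. The same proposition with $m=1$ gives
\begin{equation*}
\int_{B_r(q)}\lambda\,dV\le Cr^2\Bigl(\int_{B_r(q)}\lambda^2\,dV\Bigr)^{1/2}\le CNr^3.
\end{equation*}
Therefore $I_2\lambda\le C\log N$, by \eqref{eqn:log}.
\end{proof}

\begin{theorem}\label{thm:hardy}
On a compact connected almost-K\"ahler $4$-manifold, every solution of \eqref{eqn:CY} satisfies
\begin{equation*}
N\le C\bigl(1+\mathcal E^{1/2}\log N\bigr).
\end{equation*}
\end{theorem}

\begin{proof}
Take $\alpha$, $u$, $a$ from Proposition~\ref{pro:prim} and set $K=\int_M\lambda\abs\alpha_*^2\,dV$. Since $du=Ja-J\alpha$ and $d\alpha=\tw-\Omega$, we have
\begin{equation*}
du\wedge\alpha\wedge\tw=\bigl(\abs\alpha_*^2-\langle\alpha,a\rangle_*\bigr)\,dV,\qquad
d\alpha\wedge\tw=(2\ee^F-\lambda)\,dV.
\end{equation*}
Stokes' theorem for the $3$-form $\lambda u\,\alpha\wedge\tw$ gives
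\begin{equation*}
K=\int_M\lambda\langle\alpha,a\rangle_*\,dV-\int_Mu\lambda\,d\ell\wedge\alpha\wedge\tw+\int_Mu\lambda(\lambda-2\ee^F)\,dV.
\end{equation*}
By \eqref{eqn:CS} we have $\int_M\lambda\abs a_*^2\,dV\le N^2\norm a_{C^0}^2$. The Cauchy-Schwarz inequality then yields
\begin{equation*}
K\le C\bigl(NK^{1/2}+\mathcal E^{1/2}K^{1/2}+N^2\bigr)\log N,
\end{equation*}
and \eqref{eqn:Etriv} implies $K^{1/2}\le CN\log N$.

Now apply Stokes' theorem to $\lambda\,\alpha\wedge\tw$:
\begin{equation*}
\int_M\lambda(\lambda-2\ee^F)\,dV=\int_M\lambda\,d\ell\wedge\alpha\wedge\tw\le\mathcal E^{1/2}K^{1/2}.
\end{equation*}
In view of \eqref{eqn:L1}, we conclude that $N^2\le C+C\mathcal E^{1/2}N\log N$.
\end{proof}

\subsection{Estimate of the first derivatives}

For the rest of this section $M=\Gamma\backslash G$ is a nilmanifold, and both $J$ and $\Omega$ are invariant.

There are three real nilpotent Lie algebras of dimension $4$. Each has a basis $X_1,\dots,X_4$ in which the only possibly non-zero brackets are
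\begin{equation}\label{eqn:brackets}
[X_1,X_2]=\kappa X_3,\qquad[X_1,X_3]=\kappa'X_4,\qquad\textup{with $\kappa,\kappa'\in\{0,1\}$}.
\end{equation}
On the Kodaira-Thurston manifold one can take
\begin{equation*}
X_1=\partial_x,\quad X_2=\partial_t,\quad X_3=\partial_y+x\partial_z,\quad X_4=\partial_z,\qquad\kappa=0,\quad\kappa'=1.
\end{equation*}
We fix such a basis and regard it as a frame on $M$. It need not be orthonormal or adapted to $J$. Let $f^1,\dots,f^4$ be the dual co-frame. Since $G$ is unimodular,
\begin{equation}\label{eqn:div}
\int_MX_jh\,dV=0,\qquad\textup{for all $h\in C^\infty(M)$}.
\end{equation}

If $X$ is an invariant vector field and $\gamma$ is a form, let $D_X\gamma$ be obtained by applying $X$ to the coefficients of $\gamma$ in the co-frame $f^k$. We write $D_j=D_{X_j}$, and $\iota_j$ for the contraction with $X_j$. The operators $D_X$ commute with all invariant bundle maps, and $[D_X,D_Y]=D_{[X,Y]}$. Moreover
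\begin{equation}\label{eqn:d}
d=\sum_{k=1}^4f^k\wedge D_k+d_0,
\end{equation}
where $d_0$ is the invariant bundle map which agrees with $d$ on invariant forms.

Set $\eta=\tw/\lambda$, so that $\abs\eta\le1$ and
\begin{equation}\label{eqn:Dw}
D_j\tw=(X_j\ell)\,\tw+\lambda\,D_j\eta.
\end{equation}
We measure the derivatives of $\tw$ by
\begin{equation*}
E_j=\int_M\Bigl((X_j\ell)^2+\lambda^2\abs{D_j\eta}^2\Bigr)\,dV,\qquad j=1,\dots,4.
\end{equation*}

\begin{proposition}\label{pro:bilinear}
Let $b$ be an invariant real bilinear form on $\bigwedge^2T^*M$. Then
\begin{equation*}
\abs{\int_Mb(\tw,D_j\tw)\,dV}\le\norm b\,NE_j^{1/2},
\end{equation*}
where $\norm b$ is the operator norm of $b$.
\end{proposition}

\begin{proof}
The symmetric part of $b$ contributes $\frac12X_j\bigl(b(\tw,\tw)\bigr)$, whose integral vanishes by \eqref{eqn:div}. By \eqref{eqn:Dw}, the skew-symmetric part $b'$ contributes $\lambda^2b'(\eta,D_j\eta)$. This is bounded by $\norm b\,\lambda\cdot\lambda\abs{D_j\eta}$, and we conclude by the Cauchy-Schwarz inequality.
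\end{proof}

For central $X_j$, the next proposition is the infinitesimal form of Donaldson's uniqueness argument \cite{D}.

\begin{proposition}\label{pro:energy}
Let $\beta_j=\sum_kf^k\wedge\iota_{[X_j,X_k]}\tw$. Then
\begin{equation}\label{eqn:dbeta}
d\beta_j=\sum_{k=1}^4f^k\wedge D_{[X_k,X_j]}\tw
\end{equation}
and
\begin{equation}\label{eqn:energy}
cE_j\le C-2\int_M\iota_j\tw\wedge d\beta_j-\int_M\beta_j^2.
\end{equation}
\end{proposition}

\begin{proof}
The form $\eta-\Omega/2$ is anti-self-dual, hence so is $D_j\eta$, and $(D_j\eta)^2=-\abs{D_j\eta}^2dV$. Differentiating $\tw^2=2\ee^FdV$ gives $\tw\wedge D_j\tw=\ee^F(X_jF)\,dV$. Taking the wedge square of $\lambda D_j\eta=D_j\tw-(X_j\ell)\tw$, we find
\begin{align*}
-(D_j\tw)^2&=\Bigl(\lambda^2\abs{D_j\eta}^2+2\ee^F(X_j\ell)^2-2\ee^F(X_jF)(X_j\ell)\Bigr)\,dV\\
&\ge\Bigl(\lambda^2\abs{D_j\eta}^2+\ee^F(X_j\ell)^2-\ee^F(X_jF)^2\Bigr)\,dV.
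\end{align*}
Therefore
\begin{equation}\label{eqn:square}
cE_j\le C-\int_M(D_j\tw)^2.
\end{equation}

Evaluating on pairs of invariant vector fields, one sees that the Lie derivative of $\tw$ along $X_j$ is $D_j\tw-\beta_j$. Since $d\tw=0$, Cartan's formula gives
\begin{equation*}
D_j\tw=d(\iota_j\tw)+\beta_j.
\end{equation*}
Then $d\beta_j=dD_j\tw-D_jd\tw$, and \eqref{eqn:dbeta} follows from \eqref{eqn:d}. Finally, by Stokes' theorem,
\begin{equation*}
\int_M(D_j\tw)^2=2\int_M\iota_j\tw\wedge d\beta_j+\int_M\beta_j^2,
\end{equation*}
so that \eqref{eqn:square} becomes \eqref{eqn:energy}.
\end{proof}

The form $d\beta_j$ contains only derivatives in directions lying deeper than $X_j$ in the lower central series. This is where nilpotency enters.

\begin{theorem}\label{thm:Ej}
We have
\begin{equation*}
E_4\le C,\qquad E_3\le CN,\qquad E_2\le CN^{3/2},\qquad E_1\le CN^{15/8}.
\end{equation*}
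\end{theorem}

\begin{proof}
By \eqref{eqn:brackets} and \eqref{eqn:dbeta} we have $\beta_4=0$ and
\begin{align*}
\beta_3&=-\kappa'f^1\wedge\iota_4\tw,&d\beta_3&=\kappa'f^1\wedge D_4\tw,\\
\beta_2&=-\kappa f^1\wedge\iota_3\tw,&d\beta_2&=\kappa f^1\wedge D_3\tw,\\
\beta_1&=\kappa f^2\wedge\iota_3\tw+\kappa'f^3\wedge\iota_4\tw,&d\beta_1&=-\kappa f^2\wedge D_3\tw-\kappa'f^3\wedge D_4\tw.
\end{align*}
In particular $\beta_2^2=\beta_3^2=0$. Every integral $\int_M\iota_j\tw\wedge f^i\wedge D_k\tw$ is of the type considered in Proposition~\ref{pro:bilinear}, so its absolute value is at most $CNE_k^{1/2}$. Hence \eqref{eqn:energy} gives successively
\begin{equation*}
E_4\le C,\qquad E_3\le C+CNE_4^{1/2}\le CN,\qquad E_2\le C+CNE_3^{1/2}\le CN^{3/2},
\end{equation*}
and
\begin{equation}\label{eqn:E1}
E_1\le CN^{3/2}+C\abs{\int_M\beta_1^2}.
\end{equation}
Writing $\tw_{ij}=\tw(X_i,X_j)$, we have
\begin{equation*}
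\beta_1^2=-2\kappa\kappa'\,\tw_{14}\,\tw_{34}\;f^1\wedge f^2\wedge f^3\wedge f^4.
\end{equation*}
If $\kappa=0$, as on the Kodaira-Thurston manifold, the proof is finished.

Assume $\kappa=1$. Evaluating $d\tw=0$ on $(X_1,X_2,X_4)$ and on $(X_1,X_3,X_4)$, we get
\begin{equation*}
\tw_{34}=X_1\tw_{24}-X_2\tw_{14}+X_4\tw_{12},\qquad X_1\tw_{34}=X_3\tw_{14}-X_4\tw_{13}.
\end{equation*}
Multiply the first identity by $\tw_{34}$, integrate by parts the term containing $X_1$, and use the second identity:
\begin{equation*}
\int_M\tw_{34}^2\,dV=\int_M\Bigl(\tw_{24}\,(X_4\tw_{13}-X_3\tw_{14})+\tw_{34}\,(X_4\tw_{12}-X_2\tw_{14})\Bigr)\,dV.
\end{equation*}
No derivative along $X_1$ is left, so Proposition~\ref{pro:bilinear} gives
\begin{equation*}
\norm{\tw_{34}}_{L^2}^2\le CN(E_2+E_3+E_4)^{1/2}\le CN^{7/4}.
\end{equation*}
Since $\norm{\tw_{14}}_{L^2}\le CN$, the last term of \eqref{eqn:E1} is at most $CN^{15/8}$.
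\end{proof}

\subsection{$C^0$-estimate}

\begin{theorem}\label{thm:C0}
Let $(\Omega,J)$ be an invariant almost-K\"ahler structure on a $4$-dimensional nilmanifold $M$. Then every solution of \eqref{eqn:CY} satisfies
\begin{equation*}
\norm{\tw}_{C^0}\le C,
\end{equation*}
where $C$ depends only on $M$, $\Omega$, $J$ and on an upper bound for $\norm F_{C^2}$.
\end{theorem}

\begin{proof}
By \eqref{eqn:d}, the equation $d\tw=0$ reads $d_0\tw=-\sum_jf^j\wedge D_j\tw$. Thus Proposition~\ref{pro:bilinear} and Theorem~\ref{thm:Ej} give
\begin{equation*}
\int_M\abs{d_0\tw}^2\,dV=-\sum_{j=1}^4\int_M\langle d_0\tw,f^j\wedge D_j\tw\rangle\,dV\le CN\sum_{j=1}^4E_j^{1/2}\le CN^{31/16}.
\end{equation*}
By \eqref{eqn:Dw}, the same equation can be written as
\begin{equation*}
d\ell\wedge\tw=-\lambda\sum_{j=1}^4f^j\wedge D_j\eta-d_0\tw.
\end{equation*}
Using \eqref{eqn:alg} with $\xi=d\ell$, we obtain
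\begin{equation*}
\mathcal E=\int_M\Bigl(\abs{d\ell\wedge\tw}^2+\ee^F\abs{d\ell}^2\Bigr)\,dV\le C\sum_{j=1}^4E_j+C\int_M\abs{d_0\tw}^2\,dV\le CN^{31/16}.
\end{equation*}
Theorem~\ref{thm:hardy} now gives
\begin{equation*}
N\le C\bigl(1+N^{31/32}\log N\bigr).
\end{equation*}
Hence $N\le C$, and the statement follows from Theorem~\ref{thm:L2}.
\end{proof}

\section{Proof of Theorems~\ref{thm:KT} and~\ref{thm:nil}}\label{sec:proof}

It is enough to prove Theorem~\ref{thm:nil}. We use Nomizu's theorem \cite{N}: on a nilmanifold, the inclusion of the invariant forms in the de Rham complex induces an isomorphism in cohomology.

\begin{proposition}\label{pro:nomizu}
Under the hypotheses of Theorem~\textup{\ref{thm:nil}}, the class $[\Omega]$ contains an invariant symplectic form compatible with $J$. Moreover, there are $b^+(M)-1$ linearly independent closed $J$-anti-invariant $2$-forms on $M$.
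\end{proposition}

\begin{proof}
Given a form $\gamma$, let $\bar\gamma$ be the invariant form obtained by averaging its coefficients in the co-frame $f^k$ with respect to an invariant volume form. By \eqref{eqn:div} and \eqref{eqn:d}, averaging commutes with $d$. It fixes invariant forms, so by Nomizu's theorem it acts as the identity in cohomology. Thus $\bar\Omega$ is closed and cohomologous to $\Omega$. It is compatible with $J$, because $J$ has constant coefficients.

Consider the invariant metric $\bar\Omega(\cdot,J\cdot)$. The finite-dimensional space of invariant forms is preserved by $d$ and $d^*$, so every cohomology class has an invariant harmonic representative. In other words, all harmonic forms are invariant. The self-dual harmonic forms which are $L^2$-orthogonal to $\bar\Omega$ are therefore pointwise orthogonal to $\bar\Omega$, that is, $J$-anti-invariant. They form a space of dimension $b^+(M)-1$.
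\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:nil}}]
Replacing $\Omega$ by $\bar\Omega$ only changes $F$ by a fixed smooth function, so we may assume that $\Omega$ is invariant. The $C^\infty$ bounds then follow from Theorem~\ref{thm:C0} and Theorem~\ref{thm:TWY}(ii). The arguments for uniqueness and openness below are those of \cite{D}, and we include them for completeness.

If $\tw$ and $\tw'$ are two solutions, then $\gamma=\tw-\tw'$ is an exact $(1,1)$-form with $\gamma\wedge(\tw+\tw')=0$. It is thus anti-self-dual for the metric defined by $\tw+\tw'$ and $J$. Since $\int_M\gamma^2=0$, it vanishes.

To prove existence, set $F_s=\log(1-s+s\,\ee^F)$ for $0\le s\le1$. These functions satisfy \eqref{eqn:norm} and form a bounded subset of $C^\infty(M)$. Let $\mathfrak S$ be the set of those $s\in[0,1]$ for which \eqref{eqn:CY}, with $F_s$ in place of $F$, has a smooth $J$-compatible solution. Clearly $0\in\mathfrak S$.

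\smallskip
\noindent$\bullet$ \emph{$\mathfrak S$ is closed.} Let $s_k\in\mathfrak S$ converge to $s$. By the $C^\infty$ bounds, a subsequence of the corresponding solutions converges smoothly. The limit is a closed semi-positive $(1,1)$-form in $[\Omega]$ with square $\ee^{F_s}\Omega^2>0$. Hence it is positive, and $s\in\mathfrak S$.

\smallskip
\noindent$\bullet$ \emph{$\mathfrak S$ is open.} Let $\mathcal X$ be the Banach space of exact real $(1,1)$-forms of class $C^{1,1/2}$, and let $\mathcal Y$ be that of $4$-forms of class $C^{1,1/2}$ with zero integral. Consider
\begin{equation*}
T\colon\mathcal X\to\mathcal Y,\qquad T(\gamma)=(\Omega+\gamma)^2-\Omega^2.
\end{equation*}
Let $\tw$ be the solution for some $s\in\mathfrak S$. The differential of $T$ at $\tw-\Omega$ is $\gamma\mapsto2\tw\wedge\gamma$. An element of its kernel is exact and $\tilde g$-anti-self-dual, hence zero.

To see that the differential is onto, take $h\tw^2\in\mathcal Y$. By Proposition~\ref{pro:nomizu} and a dimension count, the $\tilde g$-harmonic self-dual forms are spanned by $\tw$ and by closed $J$-anti-invariant forms. The self-dual form $h\tw$ is $L^2(\tilde g)$-orthogonal to all of them. By Hodge theory and the Schauder estimates, $h\tw/2$ is the $\tilde g$-self-dual part of an exact form $\gamma$ of class $C^{1,1/2}$. Then $\gamma\in\mathcal X$ and $2\tw\wedge\gamma=h\tw^2$.

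The implicit function theorem now gives a positive solution $\Omega+d\alpha$ of class $C^{1,1/2}$ for every parameter $s'\in[0,1]$ close to $s$. We can choose $\alpha$ of class $C^{2,1/2}$ with $d^*\alpha=0$. It solves the first order system
\begin{equation*}
d^*\alpha=0,\qquad(d\alpha)^{2,0}=0,\qquad(\Omega+d\alpha)^2=\ee^{F_{s'}}\Omega^2.
\end{equation*}
Up to a bundle isomorphism, the linearization of this system is the elliptic operator $d^*\oplus d^+$, where $d^+$ refers to the metric defined by $\Omega+d\alpha$ and $J$. Thus $\alpha$ is smooth and $s'\in\mathfrak S$.

\smallskip
We conclude that $\mathfrak S=[0,1]$, and $s=1$ gives the required solution.
\end{proof}

\begin{remark}
The a priori bounds also hold if $\Omega$ only tames the invariant structure $J$, as in Donaldson's formulation. Indeed, if $\tw\in[\Omega]$ is compatible with $J$, then its average is an invariant compatible form in $[\Omega]$. Two such forms have the same square, so they coincide by uniqueness. The average therefore depends only on $J$ and $[\Omega]$, and it can be used as the reference form in Theorem~\ref{thm:nil}.
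\end{remark}

\end{document}
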